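# Soliton resolution without symmetry for damped Klein–Gordon equations with generic nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove full-time soliton resolution for the focusing damped Klein–Gordon equation in dimensions 2 and 3, for a generic nonlinearity $f(u)$ and for every global finite-energy solution. No symmetry, smallness, boundedness or nondegeneracy is assumed. The key result is that, for generic $f$, the energies of non-congruent bound states are linearly independent over $\mathbb Q$. For every subcritical pure power in dimensions $2\le d\le6$, we also prove that global solutions are bounded and that their energy stays in a ball of radius $O(\log t)$, with the optimal constant.

## 1. Introduction

Let $\alpha>0$ and $2\le d\le 6$. We study real solutions of
$$u_{tt}+2\alpha u_t-\Delta u+u=f(u),\qquad \vec u=(u,u_t)\in\mathcal H=H^1(\mathbb R^d)\times L^2(\mathbb R^d).\tag{1}$$
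Put $F(u)=\int_0^uf$. We call $f$ *admissible* if:

- $f$ is odd and $C^1$, $f'$ is locally Hölder continuous, and $f'(0)=0$;
- $f(u)=|u|^{p-1}u$ for large $|u|$, where $p>1$ and $(d-2)p<d+2$;
- $uf(u)\ge qF(u)-\kappa u^2$ for some $q>2$ and $0\le\kappa<q/2-1$.

Every subcritical pure power is admissible. Set
$$S(u)=\tfrac12\|u\|_{H^1}^2-\int F(u),\qquad E(t)=S(u(t))+\tfrac12\|u_t(t)\|_2^2,$$
so that $E'=-2\alpha\|u_t\|_2^2$. "Global" means defined for all $t\ge0$. A *bound state* is a nonzero $H^1$ solution of $-\Delta Q+Q=f(Q)$. Two bound states $Q,\tilde Q$ are *congruent* if $\tilde Q=\pm Q\circ\iota$ for an isometry $\iota$ of $\mathbb R^d$.

### Previous results

Feireisl [F] and Li–Zhao [LZ] proved, for ranges of $d$ and $p$, that a *bounded* global solution approaches a sum of separating bound states *along subsequences of times*. Both the bound states and their number may depend on the subsequence.

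Resolution for the whole limit $t\to\infty$ was proved for radial solutions by Burq–Raugel–Schlag [BRS], and in dimension one by Côte–Martel–Yuan [CMY]. For non-radial solutions with $d\ge2$, the known descriptions concern special configurations:

- one bound state satisfying a nondegeneracy or simple-degeneracy condition (Côte–Yuan [CY]);
- two ground states (Côte–Martel–Yuan–Zhao [CMYZ]);
- three or four ground states, and particular sign patterns or symmetric configurations (Ishizuka [I], Côte–Du [CD]).

Boundedness of global solutions for $p>d/(d-2)$ is recorded as unknown in [CY].

The main obstacle is that bound states are not classified when $d\geq2$. They can lack all symmetry [AMPW]. They are not known to be isolated modulo congruence, and a family of them might split into several pieces.

### New results

Fix a smooth admissible $f_0$ and an interval $I=[c_1,c_2]$, $0<c_1<c_2$, such that $f_0(u)<u$ on $(0,c_2]$. For example, in dimensions 2 and 3 one can take $f_0(u)=u^3$ and any $I\subset(0,1)$, however short.

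For $2\le k\le\infty$, let $X^k$ be the space of odd $C^k$ functions on $\mathbb R$ supported in $I\cup(-I)$, with the $C^k$ topology. Let $\mathcal O^k$ consist of those $h\in X^k$ for which $f=f_0+h$ is admissible and $f(u)<u$ on $(0,c_2]$. It is an open neighbourhood of $0$.

**Theorem 1 (soliton resolution).** *Let $d\in\{2,3\}$ and $2\le k\le\infty$. For all $h$ in a dense $G_\delta$ subset of $\mathcal O^k$, the nonlinearity $f=f_0+h$ has the following properties.*

*(a) The energies $S(Q)$ of pairwise non-congruent bound states are linearly independent over $\mathbb Q$.*

*(b) For every $\alpha>0$ and every global solution of (1), there are $J\ge0$, fixed bound states $Q_1,\dots,Q_J$, and continuous functions $x_j(t)\in\mathbb R^d$, $R_j(t)\in SO(d)$ such that, as $t\to\infty$,*
$$\Big\|u(t)-\sum_{j=1}^JQ_j\big(R_j(t)(\cdot-x_j(t))\big)\Big\|_{H^1}+\|u_t(t)\|_2\to0,\qquad |x_i(t)-x_j(t)|\to\infty\quad(i\ne j).$$
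*The number $\lim E(t)$ alone determines $J$ and the congruence classes of the $Q_j$, with multiplicity.*

Every admissible nonlinearity is a $C^1$ limit of smooth admissible ones. So the conclusions hold for nonlinearities arbitrarily close to any subcritical power. The next theorem needs no genericity.

**Theorem 2.** *Let $2\le d\le6$, let $f$ be admissible, and let $u$ be a global solution of (1).*

*(a) $\vec u$ is bounded in $\mathcal H$, $E(t)$ has a finite limit $E_\infty$, and $\|u_t(t)\|_2\to0$. Every sequence $t_n\to\infty$ has a subsequence along which*
$$u(t_n)=\sum_{j=1}^JQ_j(\cdot-x_{j,n})+o_{H^1}(1),\qquad |x_{i,n}-x_{j,n}|\to\infty\ (i\neq j),\qquad \sum_jS(Q_j)=E_\infty,\tag{2}$$
*for some $J\geq 0$ and bound states $Q_j$.*

*(b) Suppose $E_\infty>0$. Let $m>0$ be the infimum of $S$ over bound states, and put $\ell=\frac12(E_\infty/m-1)$. For every $\varepsilon>0$,*
$$\int_{|x|>(\ell+\varepsilon)\log t}\big(|\nabla u|^2+u^2\big)\,dx\to0 .$$

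In particular, $|x_j(t)|\le(\ell+o(1))\log t$ in Theorem 1. The constant $\ell$ is attained by the collinear $K$-solitons of [CD]. These have $E_\infty=Km$ and centres at $(j-\frac{K+1}2+o(1))\log t$.

We do not prove Theorem 1 for the unperturbed pure power, and we do not claim that the rotations $R_j(t)$ converge.

The core of the paper is an elliptic rigidity theorem for the distribution functions $V_Q(c)=\operatorname{Vol}\{|Q|>c\}$.

**Theorem 3 (rigidity).** *Let $d\in\{2,3\}$ and $2\le k<\infty$. Let $f\in C^k$ be admissible and not $C^{k+1}$ on any open subinterval of $I$. If $Q_1,\dots,Q_r$ are pairwise non-congruent bound states with $\sup|Q_i|>c_2$, then $V_{Q_1},\dots,V_{Q_r}$ are linearly independent in $L^2(I)$.*

The derivative of $S(Q)$ with respect to $f$ is $-V_Q$. Theorem 3 and Sard's theorem therefore let us destroy all integer relations between energies. The resulting property is a countable intersection of open conditions, so it passes from rough to smooth nonlinearities.

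To prove Theorem 3, we view the level sets as evolving in the "time" $c$ under the rough control $f(c)$. Using roughness to generate Lie brackets is an idea from hypoellipticity and rough path theory; see [HP]. That level sets are smooth even when $f$ is rough is known; see [N].

### Standard facts used

**Local theory** [BRS, Theorem 2.3]. Data of norm at most $M$ give a unique solution on an interval $[0,\tau(M)]$, bounded there by $C(M)$ in $\mathcal H$. It satisfies the energy identity, and $f(u)\in L^1_tL^2_x$ locally in time.

**Concentration compactness** ([L]; see also [JT]). Suppose $v_n$ is bounded in $H^1$ and $S'(v_n)\to0$ in $H^{-1}$. Then along a subsequence $v_n=\sum_{j\le J}Q_j(\cdot-x_{j,n})+o_{H^1}(1)$, with $J\ge0$ bound states, mutually diverging centres, and $S(v_n)\to\sum S(Q_j)$.

**Bound states** are classical solutions and are $O(e^{-|x|/2})$. Since $|f(u)|\le\varepsilon|u|+C_\varepsilon|u|^p$, they satisfy
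$$\|Q\|_{H^1}^2\le C\|Q\|_{p+1}^{p+1}\le C\sup_x\|Q\|_{L^{p+1}(B(x,1))}^{p-1}\|Q\|_{H^1}^2 .$$
Hence there is $\eta_0>0$, depending only on $f$ and $d$, such that
$$\sup_x\|Q\|_{L^{p+1}(B(x,1))}\ge2\eta_0.\tag{3}$$
Also $S(Q)=S(Q)-q^{-1}\langle S'(Q),Q\rangle\ge c\|Q\|_{H^1}^2$, which gives $m>0$.

## 2. Proof of Theorem 3

Suppose $\sum a_iV_{Q_i}=0$ a.e. on $I$ is a nontrivial relation. We may assume that all $a_i\ne0$. We will find two congruent $Q_i$ whose coefficients have opposite signs.

### 2.1. Level sets and their invariants

By Schauder theory, $Q_i\in C^{k+1,1/2}_{\rm loc}\subset C^3$. The critical values of $|Q_i|$ in $I$ form a compact set, which is null by Sard's theorem since $d\le3$. Choose an open interval $I'\subset I$ of common regular values.

For $c\in I'$, let $\Sigma_c$ be the disjoint union of the nonempty compact hypersurfaces $\{|Q_i|=c\}$. Let $\Sigma_c^\pm$ be the part with $\pm a_i>0$. Near each of these hypersurfaces, $w=|Q_i|$ solves $\Delta w=g(w)$, where $g(c)=c-f(c)$. Define
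$$n=\frac{\nabla w}{|\nabla w|},\qquad N=\tfrac12|\nabla w|^2,\qquad A(X,Y)=(\partial_Xn)\cdot Y,\qquad H=\operatorname{tr}A,$$
where $X,Y$ are tangent vectors. Unless otherwise indicated, $\nabla$ and $\Delta$ denote the intrinsic operators of the hypersurface in the rest of this section.

An *invariant* is a finite sum of terms $a(N)\,C$. Here $a\in C^\infty(0,\infty)$, and $C$ is a complete contraction of a (possibly empty) product of tensors $\nabla^jA$ ($j\ge0$), $\nabla^jN$ ($j\ge1$) and, if $d=3$, the area form. We regard an invariant as a formula that can be evaluated on any cooriented hypersurface carrying a positive function $N$.

An invariant is *polynomial* if its coefficients $a$ are polynomials; then $N$ may have any sign. It is *geometric* if it does not involve $N$. Put
$$\langle\Lambda\rangle(c)=\sum_ia_i\int_{\{|Q_i|=c\}}\Lambda .$$

**Lemma 4.** *Each $\Sigma_c$ is smooth, and $N$ is smooth on it. Every invariant $\Lambda$ is $C^{k+1}$ jointly in $c$ and in local graph coordinates on $\Sigma_c$. In particular, $\langle\Lambda\rangle\in C^{k+1}(I')$.*

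*Proof.* Locally write the level sets as $x_d=\varphi(y,c)$, with $\varphi_c>0$. Then $\varphi\in C^{k+1,1/2}$ and
$$\varphi_c^2\Delta_y\varphi-2\varphi_c\nabla_y\varphi\cdot\nabla_y\varphi_c+(1+|\nabla_y\varphi|^2)\varphi_{cc}+g(c)\varphi_c^3=0 .$$
This equation is elliptic and invariant under translations in $y$. Its linearization has $C^{k-1,1/2}$ coefficients. Difference quotients in $y$ and interior Schauder estimates give, by induction, $\partial_y^\gamma\varphi\in C^{k+1,1/2}$ for every multi-index $\gamma$.

Solving the equation for $\varphi_{cc}$ now gives $\partial_y^\gamma\varphi_{cc}\in C^k$. Hence $\partial_y^\gamma\varphi_c\in C^{k+1}$. Since $N=(1+|\nabla_y\varphi|^2)/(2\varphi_c^2)$, every invariant is a smooth function of finitely many $\partial_y^\gamma\varphi$ and $\partial_y^\gamma\varphi_c$. A partition of unity gives the last assertion. ∎

Let a hypersurface move with normal speed $\psi$, while $N$ changes at rate $\nu$ along normal trajectories. The metric changes at rate $2\psi A$, the area element at relative rate $\psi H$, and the shape operator at rate $-\nabla^2\psi-\psi A^2$. So the rate of change of an invariant $\Lambda$ is a linear differential expression $\Lambda'(\psi,\nu)$. For a geometric invariant $L$ we write $L'\psi$. For instance,
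$$H'\psi=-\Delta\psi-|A|^2\psi .$$

For $b\in C^\infty(0,\infty)$, define operators on invariants by
$$\partial\Lambda=\Lambda'(0,1),\qquad X_b\Lambda=\Lambda'\big(b'(N),-Hb(N)\big),\qquad \delta_b\Lambda=X_b\Lambda+b'(N)H\Lambda .$$
The operator $\partial$ simply differentiates the coefficient functions of $N$. By the Leibniz rule,
$$\partial X_b-X_b\partial=X_{b'},\qquad \partial\delta_b-\delta_b\partial=\delta_{b'} .\tag{4}$$

Let $\mathcal N$ be the space of invariants with $\langle\Lambda\rangle\equiv0$ on $I'$. Let $\mathcal Z$ be the space of invariants that vanish pointwise on every $\Sigma_c$, $c\in I'$.

**Lemma 5.** *For every smooth $b$, we have $\delta_b\mathcal N\subset\mathcal N$, $X_b\mathcal Z\subset\mathcal Z$ and $b(N)\in\mathcal N$.*

*Proof.* Let $b_0(N)=\sqrt{2N}$. As $c$ increases, $\Sigma_c$ moves with speed $b_0'(N)$. The function $N$ changes at rate $w_{nn}$, which equals $g(c)-Hb_0(N)$ by the equation for $w$. Therefore
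$$\frac d{dc}\langle\Lambda\rangle=\langle\delta_{b_0}\Lambda\rangle+g(c)\langle\partial\Lambda\rangle .$$
Let $\Lambda\in\mathcal N$. If $\langle\partial\Lambda\rangle$ were nonzero at some point, then $g=-\langle\delta_{b_0}\Lambda\rangle/\langle\partial\Lambda\rangle$ would be $C^{k+1}$ nearby, by Lemma 4. This is excluded by hypothesis. So $\partial\Lambda\in\mathcal N$, and then $\delta_{b_0}\Lambda\in\mathcal N$.

By (4), $\delta_b\mathcal N\subset\mathcal N$ whenever $b$ is a linear combination of derivatives of $b_0$. These combinations are the functions $\sqrt N\times(\text{polynomial in }1/N)$. They are dense in $C^\infty$ on compact subintervals of $(0,\infty)$. For fixed $\Lambda$ and $c$, the number $\langle\delta_b\Lambda\rangle(c)$ is continuous in $b$. This proves the first claim.

If $\Lambda\in\mathcal Z$, then $X_{b_0}\Lambda+g(c)\partial\Lambda=0$ pointwise. The same argument, with $y$ fixed in graph coordinates, proves the second claim.

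Finally, differentiating $\sum a_iV_{Q_i}=0$ on $I'$ with the coarea formula gives $N^{-1/2}\in\mathcal N$. Apply $\partial$ repeatedly and use density again. ∎

### 2.2. An algebra inside $\mathcal N$

Let $\mathcal N_0$ be the space of polynomial invariants in $\mathcal N$. For geometric $L$, put $Y_L\Lambda=\Lambda'(0,L)$. Define the vector space
$$\mathcal L=\{L\text{ geometric}:\ Y_L\mathcal N_0\subset\mathcal N_0\}.$$
Since $Y_H=-\delta_1$, we have $H\in\mathcal L$.

Let $T_L$ be the substitution $N\mapsto N+L$. On polynomial invariants, $T_L=\exp Y_L$ is a finite sum. Thus $T_L\mathcal N_0\subset\mathcal N_0$ for $L\in\mathcal L$. Let $\mathcal A$ be the unital algebra generated by $\mathcal L$.

**Lemma 6.** *We have $\mathcal A[N]\subset\mathcal N$. Moreover, for $L\in\mathcal L$ and $j\ge0$,*
$$L^{[j]}:=L'(L^j)+\frac{HL^{j+1}}{j+1}\in\mathcal L.$$

*Proof.* By Lemma 5, $(N+L)^j=T_L(N^j)\in\mathcal N$. Rescaling $L$ gives $(tN+L)^j\in\mathcal N$ for $t\neq0$, and hence for all real $t$. By polarization, these powers span $\mathcal A[N]$.

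Next take $b(N)=N^{j+1}/(j+1)$. The operator $T_{tL}\delta_bT_{-tL}$ preserves $\mathcal N_0$. By the chain rule it maps $\Lambda$ to $\Lambda'(\psi,\nu)+\psi H\Lambda$, where
$$\psi=(N+tL)^j,\qquad \nu=-\frac{H(N+tL)^{j+1}}{j+1}-tL'\psi .$$
This is a polynomial in $t$, and its coefficient of $t^{j+1}$ is $-Y_{L^{[j]}}\Lambda$. So $Y_{L^{[j]}}$ preserves $\mathcal N_0$. ∎

Call $x\in\Sigma_c^+$ and $y\in\Sigma_c^-$ *partners* if every element of $\mathcal A[N]$ takes the same value at $x$ and at $y$. Put $P=|\nabla H|^2$.

**Lemma 7.** *Every point of $\Sigma_c$ has a partner. The following quantities agree at partners:*
$$N,\quad H,\quad |A|^2,\quad \Delta H,\quad \nabla v\cdot\nabla\tilde v,\quad A(\nabla v,\nabla\tilde v)\qquad(v,\tilde v\in\{H,P\}).$$

*Proof.* Let $W$ be a finite list of elements of $\mathcal A[N]$. Equip $\Sigma_c^\pm$ with the area measures weighted by $|a_i|$. By Lemma 6, their push-forwards under $W$ have the same moments. They are compactly supported, so they coincide. Comparing supports gives $W(\Sigma_c^+)=W(\Sigma_c^-)$; in particular, both sets are nonempty. Compactness and the finite intersection property now give partners.

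Say that a geometric invariant has *order* at most $s$ if it involves only $\nabla^jA$ with $j\le s-2$. Its linearization is then a differential operator of order at most $s$. Let $\mathcal L_4$ consist of the elements of $\mathcal L$ of order at most 4, and let $\mathcal A_4$ be the algebra they generate. The space $\mathcal L_4$ contains $H$ and
$$H^{[0]}=H^2-|A|^2,\qquad H^{[1]}=-\Delta H-|A|^2H+\tfrac12H^3,\qquad H^{[2]}=-\Delta(H^2)-|A|^2H^2+\tfrac13H^4 .$$
Hence $H,|A|^2,\Delta H,P\in\mathcal A_4$.

The invariant $L_8=(H^{[1]})^{[1]}\in\mathcal L$ equals $-\Delta^3H$ plus terms of order at most 7. Let $v\in\mathcal L_4$ and $L=L_8+tv$. Then $L'$ equals $\Delta^4$ plus an operator of order at most 7. By Lemma 6, $L'(L^j)\in\mathcal A$ for all $j$. Evaluating $L'\big((L-L(x))^8\big)$ at $x$ gives
$$8!\,|\nabla L|^8=\sum_{j=0}^8\binom8j(-L)^{8-j}L'(L^j)\in\mathcal A .$$
The coefficient of $t^8$ shows that $|\nabla v|^8\in\mathcal A$. So $|\nabla v|^2$ agrees at partners. By polarization and the Leibniz rule, so does $\nabla v\cdot\nabla\tilde v$ for all $v,\tilde v\in\mathcal A_4$.

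Let $D$ be the derivation $DL=L'1$ on geometric invariants. It does not raise the order. For $L\in\mathcal L$ we have $DL=L^{[0]}-HL$, so $D$ preserves $\mathcal A$ and $\mathcal A_4$. For $v\in\mathcal L_4$,
$$D|\nabla v|^8=8|\nabla v|^6\big(\nabla v\cdot\nabla Dv-A(\nabla v,\nabla v)\big)\in\mathcal A .$$
Thus $A(\nabla v,\nabla v)$ agrees at partners where $\nabla v\ne0$. Where $\nabla v=0$, it vanishes at both. Polarization and the Leibniz rule finish the proof. ∎

We will use the following consequence of Baire's theorem.

**Matching.** *Let $U\subset\Sigma_c^\pm$ be open and nonempty. Suppose the partners of its points are covered by a family of open sets $V\subset\Sigma_c^\mp$. Then there are a nonempty open $U'\subset U$ and one of the sets $V$ such that every point of $U'$ has a partner in $V$.*

Indeed, cover the union of the family by countably many compact sets, each contained in one $V$. The points of $U$ having a partner in a given compact set form a closed subset of $U$. One of these closed subsets has interior.

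### 2.3. Congruence

We claim that, for some $c$, an isometry of $\mathbb R^d$ maps an open piece of $\Sigma_c^+$ onto an open piece of $\Sigma_c^-$ and preserves $n$ and $N$. By the fundamental theorem of curves and surfaces, it suffices to find a diffeomorphism of open pieces that preserves the metric, $A$ and $N$.

When $d=3$, write $[v,\tilde v]=n\cdot(\nabla v\times\nabla\tilde v)$. Then
$$X_b[v,\tilde v]=[X_bv,\tilde v]+[v,X_b\tilde v]-b'H[v,\tilde v].$$

**Case 1: $d=3$ and $[H,P]\notin\mathcal Z$.** Then $(H,P)$ is a coordinate system on an open subset $U$ of some $\Sigma_c$. The Gram matrix of $\nabla H,\nabla P$ agrees at partners. So $(H,P)$ is also a coordinate system near each partner of a point of $U$.

By Matching, the identity map in these coordinates sends the points of some open set to partners. By Lemma 7, it preserves the metric, $A$ and $N$.

**Case 2: Case 1 fails and $P\notin\mathcal Z$.** We first show that, near every point where $P>0$, the five quantities
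$$N,\quad P,\quad \Delta H,\quad |A|^2,\quad A(\nabla H,\nabla H)\tag{5}$$
are functions of $H$. This is automatic for $d=2$. Let $d=3$, so that $[H,P]\in\mathcal Z$.

We use two rules. First, if $\Lambda\in\mathcal Z$, then the coefficient of each $b^{(j)}(N)$ in $X_b\Lambda$ lies in $\mathcal Z$, because the jet of $b$ at a point is arbitrary. Second, polynomial elements of $\mathcal Z$ remain in $\mathcal Z$ under $T_{tH}=\exp(-tX_1)$.

We have
$$X_bH=-b'''|\nabla N|^2-b''\Delta N-b'|A|^2,\qquad X_bP=2\nabla H\cdot\nabla X_bH-2b'A(\nabla H,\nabla H).\tag{6}$$
The coefficient of $b^{(5)}$ in $X_b[H,P]$ is therefore $-2|\nabla N|^2(\nabla H\cdot\nabla N)[H,N]$. Apply $T_{tH}$ and take the coefficient of $t^3$. This gives $P^2[H,N]\in\mathcal Z$, and hence $[H,N]\in\mathcal Z$.

On the level sets, $X_b[H,N]$ now reduces to $[X_bH,N]$. By (6), $[\Delta N,N]$ and $[|A|^2,N]$ lie in $\mathcal Z$. Applying $T_{tH}$ again shows that $[\Delta H,H]$ and $[|A|^2,H]$ lie in $\mathcal Z$. This handles the first four quantities in (5).

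For the fifth, take $b(N)=N$ in $X_b[H,P]=0$. Where $P>0$, what we have just proved reduces this identity to $[H,A(\nabla H,\nabla H)]=0$.

By Matching and Lemma 7, there are pieces of $\Sigma_c^+$ and $\Sigma_c^-$ with $P>0$ on which the quantities (5) are the *same* functions of $H$, over a common open interval. If $d=2$, the metric is $dH^2/P$ and the curvature is $H$, so the claim follows.

If $d=3$, choose on both pieces a level curve of $H$ with the same value. Let $\theta$ be arclength on this curve, extended to be constant along the gradient lines of $H$. The metric becomes $dH^2/P+\varrho^2d\theta^2$, with $\varrho=1$ on the chosen curve. The identity
$$\Delta H=\varrho^{-1}\sqrt P\,\partial_H\big(\varrho\sqrt P\big)$$
shows that $\varrho$ is the same function of $H$ on both pieces. In the associated orthonormal frame,
$$A_{11}=A(\nabla H,\nabla H)/P,\qquad A_{22}=H-A_{11},\qquad 2A_{12}^2=|A|^2-A_{11}^2-A_{22}^2 .$$
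Restrict to a subinterval on which $A_{12}^2$ vanishes identically or nowhere. After reversing $\theta$ on one piece if necessary, the second fundamental forms agree. This proves the claim.

**Case 3: $P\in\mathcal Z$.** Then $\Delta H\in\mathcal Z$. The coefficient of $b^{(5)}$ in $X_b(\Delta H)$ is $-|\nabla N|^4$. So both $H$ and $N$ are constant on each component of $\Sigma_c$. Each component is a circle if $d=2$, and a round sphere if $d=3$ by Alexandrov's theorem on compact embedded surfaces of constant mean curvature. Components containing partners have the same $N$ and the same signed $H$. This proves the claim.

The claim gives indices with $a_i>0>a_j$, a sign, and an isometry $\iota$, such that $z=Q_i\mp Q_j\circ\iota$ has zero Cauchy data on a piece of smooth hypersurface. It satisfies $|\Delta_{\mathbb R^d}z|\le C|z|$ on $\mathbb R^d$. Near that piece, the function equal to $z$ on one side and $0$ on the other lies in $H^2$ and satisfies the same inequality. Unique continuation from open sets, applied first to this function and then to $z$, gives $z\equiv0$.

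So $Q_i$ and $Q_j$ are congruent. This contradiction proves Theorem 3. ∎

## 3. Proof of Theorem 1(a)

Write $S_h$ for the functional associated with $f_0+h$. For $h\in\mathcal O^2$, every bound state has $\sup|Q|>c_2$, as one sees by evaluating the equation at a maximum of $|Q|$.

Let $\mathcal K_n(h)$ be the set of bound states with $|Q|\le ne^{-|x|/2}$. Every bound state lies in some $\mathcal K_n(h)$. Elliptic estimates give the following compactness property.

**(C)** If $h_l\to h$ in $\mathcal O^2$ and $Q_l\in\mathcal K_n(h_l)$, then a subsequence of $Q_l$ converges uniformly and in $H^2$ to an element of $\mathcal K_n(h)$.

**Step 1: transversality.** Fix a finite $k\ge2$. Choose $\gamma_1,\gamma_2,\ldots\in X^\infty$ whose restrictions are dense in $L^2(I)$, and put $\Gamma_l(u)=\int_0^u\gamma_l$. Then
$$\int_{\mathbb R^d}\Gamma_l(Q)\,dx=\int_I\gamma_l(c)V_Q(c)\,dc.\tag{7}$$
For $a\in\mathbb Z^r$ and $l,n\in\mathbb N$, let $\mathcal B(a,l,n)$ be the set of $h\in\mathcal O^k$ for which some $Q_1,\dots,Q_r\in\mathcal K_n(h)$ satisfy
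$$\sum a_iS_h(Q_i)=0,\qquad\Big|\sum a_i\int\Gamma_l(Q_i)\Big|\ge\frac1n.\tag{8}$$
This set is closed by (C). We show that it has empty interior. Since $X^\infty$ is dense in $X^k$, it suffices to prove that, for smooth $h$, the set of $\tau$ with $h+\tau\gamma_l\in\mathcal B(a,l,n)$ is Lebesgue null.

For $\mathbf u\in H^2(\mathbb R^d)^r$, put
$$\Phi(\tau,\mathbf u)=\sum a_iS_{h+\tau\gamma_l}(u_i),\qquad \mathcal E(\tau,\mathbf u)=\big(S'_{h+\tau\gamma_l}(u_i)\big)_{i}\in(L^2)^r .$$
Both maps are smooth, because the nonlinearity is smooth and $d\le3$.

Let $(\tau_0,\mathbf Q)$ be a zero of $\mathcal E$ satisfying (8). There $D_{\mathbf u}\mathcal E$ is a direct sum of operators $-\Delta+1-V$ with $V\to0$ at infinity. So it is self-adjoint and Fredholm. Let $K$ be its finite-dimensional kernel.

Apply the implicit function theorem to the component of $\mathcal E$ orthogonal to $K$. It shows that all nearby zeros of $\mathcal E$ have the form $(\tau,\mathbf Q+z+\xi(\tau,z))$, with $z\in K$ and $\xi$ smooth. Set
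$$\phi(\tau,z)=\Phi\big(\tau,\mathbf Q+z+\xi(\tau,z)\big).$$
At a zero of $\mathcal E$ we have $D_{\mathbf u}\Phi=0$, and therefore
$$\nabla_z\phi=0,\qquad\partial_\tau\phi=-\sum a_i\int\Gamma_l(u_i).$$
By (8), the set $\{\phi=0\}$ is locally a smooth graph $\tau=\vartheta(z)$. Every nearby zero of $\mathcal E$ satisfying (8) has $\tau$ equal to a critical value of $\vartheta$. These values form a null set by Sard's theorem. By separability, countably many such neighbourhoods suffice. So $\mathcal B(a,l,n)$ is nowhere dense.

**Step 2: density for finite $k$.** The functions $h\in X^k$ for which $h^{(k)}$ is $n$-Lipschitz on a given rational subinterval of $I$ form a closed set with empty interior. By Baire's theorem, a dense set of $h\in\mathcal O^k$ avoids all these sets and all the sets $\mathcal B(a,l,n)$.

For such an $h$, suppose $\sum a_iS_h(Q_i)=0$, with integers $a_i$ and pairwise non-congruent $Q_i$. Then $\sum a_i\int\Gamma_l(Q_i)=0$ for all $l$. By (7), $\sum a_iV_{Q_i}=0$ a.e. on $I$. Theorem 3 gives $a=0$. Thus (a) holds on a dense subset of $\mathcal O^k$ for every finite $k\geq 2$.

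**Step 3: the $G_\delta$ property and the case $k=\infty$.** Congruence classes are closed in $H^1$, and they are orbits of an isometric action. So distinct classes are at positive distance.

For $0\neq a\in\mathbb Z^r$, let $\mathcal C(a,n)$ be the set of $h\in\mathcal O^2$ for which there are $Q_i\in\mathcal K_n(h)$ with $\sum a_iS_h(Q_i)=0$ and with classes at mutual distance at least $1/n$. Property (a) fails exactly on the union of these countably many sets.

Each $\mathcal C(a,n)$ is closed in $\mathcal O^2$ by (C). By Step 2, $\mathcal O^k\setminus\mathcal C(a,n)$ is open and dense in $\mathcal O^k$ for finite $k$. Its smooth elements are therefore dense in $\mathcal O^k$ for every finite $k$. Hence $\mathcal O^\infty\setminus\mathcal C(a,n)$ is open and dense in $\mathcal O^\infty$. Baire's theorem completes the proof. ∎

## 4. Proof of Theorems 2(a) and 1(b)

Let $f$ be admissible and $u$ global. By subcriticality and interpolation, the maps
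$$v\mapsto f(v)\in H^{-1},\qquad v\mapsto\int F(v),\qquad v\mapsto\int vf(v)\tag{9}$$
are uniformly continuous for the $L^2$ distance on bounded subsets of $H^1$. Likewise, $\int f(v_n)z_n\to0$ if $v_n,z_n$ are bounded in $H^1$ and $z_n\to0$ in $L^2$.

### Boundedness

Put $y(t)=\frac12\|u\|_2^2+\alpha\int_0^t\|u\|_2^2$. For a constant $c_0>0$,
$$y''=\|u_t\|_2^2-\|u\|_{H^1}^2+\int uf(u)\ \ge\ (1+\tfrac q2)\|u_t\|_2^2+(\tfrac q2-1-\kappa)\|u\|_{H^1}^2-qE\ \ge\ c_0\|\vec u\|_{\mathcal H}^2-qE.\tag{10}$$

We first apply Levine's concavity method. Let $B=\|u_t\|_2^2+2\alpha\int_0^t\|u_t\|_2^2$. The energy identity and Cauchy–Schwarz give
$$y''\ge(1+\tfrac q2)B-qE(0),\qquad \big(y'-\alpha\|u(0)\|_2^2\big)^2\le2yB .$$
Suppose $\int_0^\infty\|u_t\|_2^2=\infty$. Then $B\to\infty$ and $y'\to\infty$. Since $q>2$, we get $yy''\ge(1+\delta)(y')^2$ for large $t$ and some $\delta>0$. Thus $y^{-\delta}$ is positive, concave and strictly decreasing on a half-line, which is impossible. Hence
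$$\int_0^\infty\|u_t\|_2^2\,dt<\infty,\tag{11}$$
and $E_\infty$ is finite.

By (11), $\|u\|_2^2=O(1+t)$, so $y=O(1+t^2)$. Then (10) gives $\liminf\|\vec u(t)\|_{\mathcal H}<\infty$.

Suppose $\vec u$ is unbounded. For every sufficiently large $M$, continuity gives times $t_n\to\infty$ with $\|\vec u(t_n)\|_{\mathcal H}=M$. On $[t_n,t_n+\tau(M)]$ the solution is bounded by $C(M)$, and $u(t)-u(t_n)\to0$ in $L^2$ by (11). By (9) and the convergence of the energy, $\|\vec u(t)\|_{\mathcal H}\to M$ uniformly on these intervals.

Take $\theta\ge0$ in $C_c^\infty(0,\tau(M))$ with integral 1. Since $y'=\langle u,u_t\rangle+\alpha\|u\|_2^2$ and $\int\theta'=0$,
$$\int\theta(t-t_n)y''\,dt=-\int\theta'(t-t_n)y'\,dt\to0 .$$
So (10) gives $c_0M^2\le qE_\infty$. This is false for large $M$. Hence $\vec u$ is bounded.

### Sequential decomposition

Now $u_{tt}$ is bounded in $H^{-1}$, so (11) implies $u_t\to0$ in $H^{-1}$. Let $v(t)=\int_t^{t+1}u(s)\,ds$. Uniformly for $s\in[t,t+1]$, we have $u(s)-v(t)\to0$ in $L^2$. Averaging (1) and using (9) gives $S'(v(t))\to0$ in $H^{-1}$.

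Integrating the identity in (10) over $[t,t+1]$ gives
$$\int_t^{t+1}\|u\|_{H^1}^2=\int vf(v)+o(1)=\|v\|_{H^1}^2+o(1).$$
Averaging the energy, we conclude that $S(v(t))\to E_\infty$. For $s\in[t,t+1]$,
$$E(s)=S(v)+\tfrac12\|u_t(s)\|_2^2+\tfrac12\|u(s)-v\|_{H^1}^2+\langle S'(v)+f(v),u(s)-v\rangle+o(1).$$
The pairing tends to zero. Therefore $\|u_t(s)\|_2+\|u(s)-v(t)\|_{H^1}\to0$, uniformly in $s\in[t,t+1]$. In particular,
$$\sup_{|\tau|\le2}\|u(t+\tau)-u(t)\|_{H^1}\to0.\tag{12}$$
Concentration compactness applied to $v(t_n)$ gives (2). This proves Theorem 2(a). ∎

### Full-time resolution

Assume property (a) of Theorem 1. Any two decompositions (2) have the same total energy $E_\infty$. By linear independence, they contain each congruence class the same number of times.

So there are fixed $J$ and $Q_1,\dots,Q_J$ such that, along the whole sequence of integers,
$$u(n)=\sum_{j=1}^JU_{j,n}+o_{H^1}(1),\qquad U_{j,n}=\pm Q_j\big(R_{j,n}(\cdot-x_{j,n})\big),$$
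with $R_{j,n}\in O(d)$ and mutually diverging centres. Otherwise some subsequence would contradict (2).

It remains to fix the signs and choose continuous parameters. By (12), for large $n$ each $x_{j,n}$ is within a bounded distance of exactly one centre at time $n+1$. By compactness of $O(d)$ and separation of the centres, the corresponding terms differ by $o(1)$ in $H^1$. Relabel inductively so that $U_{j,n+1}-U_{j,n}\to0$.

The terms $U_{j,n}$ lie in finitely many orbits of the group of orientation-preserving isometries, and distinct orbits are at positive distance. Hence, after renaming the $Q_j$, we have $U_{j,n}=Q_j\circ\iota_{j,n}^{-1}$ for large $n$, with $\iota_{j,n}$ in this group.

The elements $\iota_{j,n}^{-1}\iota_{j,n+1}$ approach the stabilizer of $Q_j$, which is compact. Multiplying successively on the right by elements of the stabilizer, we may assume that they tend to the identity. This moves the centres by bounded amounts. Interpolating between consecutive integers and using (12) proves Theorem 1(b). ∎

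## 5. Proof of Theorem 2(b)

Write $E=E_\infty\geq m$. With $\eta_0$ from (3), let
$$Z(t)=\{x:\|u(t)\|_{L^{p+1}(B(x,1))}\ge\eta_0\},\qquad r(t)=\max_{x\in Z(t)}|x| .$$
Along any sequence as in (2), the sets $Z(t_n+\tau)$, $|\tau|\le2$, stay at bounded Hausdorff distance from the set of centres. Arguing by contradiction, we obtain two facts, uniformly in $|\tau|\le2$.

- For large $t$, $Z(t)$ is nonempty and compact, and its Hausdorff distance from $Z(t+\tau)$ is at most a constant $C_0$.
- The $H^1$ and $L^{p+1}$ norms of $u(t+\tau)$ on $\{\operatorname{dist}(\cdot,Z(t))>R\}$ tend to zero as $t,R\to\infty$.

So it suffices to prove $\limsup r(t)/\log t\le\ell$.

**Lemma 8.** *Let $0<\sigma<1$. For all large integers $l$ and all $\rho>0$,*
$$\int_l^{l+1}\!\!\int_{\operatorname{dist}(x,Z(l))\ge\rho}\big(|\nabla u|^2+u^2+|u|^{p+1}\big)\le Ce^{-2\sigma\rho}+C\int_{l-1}^{l+2}\|u_t\|_2^2,$$
*with $C$ independent of $l$ and $\rho$.*

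*Proof.* Use the Agmon weight $W=\exp\big(\sigma\min\{\operatorname{dist}(x,Z(l))-\rho,0\}\big)$. It satisfies $W\le1$ and $|\nabla W|\le\sigma W$. Let $\theta(t)$ be a translate of a fixed cutoff, equal to 1 on $[l,l+1]$ and supported in $(l-1,l+2)$. Testing (1) against $\theta^2W^2u$ gives
$$(1-\sigma^2)\int\theta^2\|Wu\|_{H^1}^2\le\iint\theta^2W^2uf(u)+\iint W^2\big(\theta^2u_t^2+2\theta(\theta'-\alpha\theta)uu_t\big).$$
We have $uf(u)\le\varepsilon u^2+C_\varepsilon|u|^{p+1}$. By the Hölder and Sobolev inequalities,
$$\int W^2|u|^{p+1}\le Ce^{2\sigma(R-\rho)}+C\|u\|_{L^{p+1}(\operatorname{dist}(\cdot,Z(l))>R)}^{p-1}\|Wu\|_{H^1}^2 .$$
Fix $\varepsilon$ small, then $R$ large, and apply Young's inequality to the term containing $uu_t$. For large $l$, this bounds $\int\theta^2\|Wu\|_{H^1}^2$ by the asserted right-hand side. Finally, $W=1$ on the region in the statement, and $\|Wu\|_{p+1}^{p+1}\le C\|Wu\|_{H^1}^2$. ∎

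Let $e=\frac12(u_t^2+|\nabla u|^2+u^2)-F(u)$ and $\Theta=\nabla u\otimes\nabla u+(u_t^2-e)\mathrm{Id}$. The local energy and momentum laws are
$$e_t=\operatorname{div}(u_t\nabla u)-2\alpha u_t^2,\qquad(\partial_t+2\alpha)(u_t\nabla u)=\operatorname{div}\Theta .$$
They follow by mollification in $x$, since $f(u)\in L^1_{\rm loc}L^2$. For a smooth $\phi(t,x)$ with compact spatial support, put
$$\mathcal M[\phi]=\int\phi e-\frac1{2\alpha}\int u_t\nabla u\cdot\nabla\phi.$$
Then
$$\frac d{dt}\mathcal M[\phi]=\mathcal M[\phi_t]-2\alpha\int\phi u_t^2+\frac1{2\alpha}\int\nabla^2\phi:\Theta.\tag{13}$$

**The barrier.** Suppose $\limsup r(t)/\log t>\lambda(\ell+\delta)$ for some $\lambda>1$ and $\delta>0$. Fix $0<\eta<\frac14$ and $\sigma<1$ with $\sigma(1-4\eta)\lambda>1$. For large integers $n$, set
$$s(t)=\lambda\log t+n(1+r(n)).$$
Let $t_n>n$ be the first integer with $r(t_n)\ge(\ell+\delta)s(t_n)$. Then $r\le(\ell+\delta)s+C_0$ on $[n,t_n]$. Let $\omega_n$ be the direction of a farthest point of $Z(t_n)$. We may assume $\omega_n\to\omega$.

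Choose a smooth even convex function $\beta$ with $\beta(y)=|y|/2$ for $|y|\ge\eta$. Then $|y|\le2\beta(y)\le\max(|y|,\eta)$. Choose $\chi\ge0$ in $C_c^\infty(\mathbb R^d)$, equal to 1 on $\{|z|\le\ell+\delta+1\}$. For $|y|\le E/m$, define
$$\phi_y=s\,\chi\Big(\frac xs\Big)\beta\Big(\frac{x\cdot\omega_n}s-y\Big),\qquad\Psi_y=\mathcal M[\phi_y]-s\Big(\frac{my^2}2+\frac{E^2}{8m}\Big),\qquad\Psi=\max_y\Psi_y .$$

Take any times $\tau_n\in[n,t_n]$. Along a subsequence, (2) holds at the times $\tau_n$, and $x_{j,n}/s(\tau_n)\to z_j$ with $|z_j|\le\ell+\delta$. Put $m_j=S(Q_j)\ge m$ and $v_j=z_j\cdot\omega$, so that $\sum m_j=E$. The energy density differs by $o(1)$ in $L^1$ from the sum of the energy densities of the translated $Q_j$. Hence, uniformly in $y$,
$$\frac{\Psi_y(\tau_n)}{s(\tau_n)}\to G(y)-\frac{my^2}2-\frac{E^2}{8m},\qquad G(y)=\sum_jm_j\beta(y-v_j).\tag{14}$$

**Maximizers lie in gaps between solitons.** A maximizer $y\in\mathbb R$ of the limit in (14) satisfies $my=G'(y)$, so $|y|\le E/(2m)$. It follows that maximizers of $\Psi_y(\tau_n)$ accumulate only at such points.

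At such a point, $G(y+h)-G(y)-G'(y)h\le mh^2/2$ for all $h\in\mathbb R$. Each summand of $G$ is convex, and $m_j\ge m$. So for each $j$, with $\xi=y-v_j$,
$$\beta(\xi+h)-\beta(\xi)-\beta'(\xi)h\le h^2/2 .$$
Adding the cases $h=\pm\frac12$ gives $2\beta(\xi)\ge\frac14$, so $|\xi|\ge\frac14>\eta$. Taking $h=-\operatorname{sgn}\xi$ then gives $1-|\xi|\le\frac12$. Thus
$$|y-v_j|\ge\tfrac12\quad\text{for all }j.\tag{15}$$

Along maximizers converging to $y$, it follows that
$$\frac{\mathcal M[\partial_t\phi_y]}{s'}\to\sum m_j\big(\beta(v_j-y)-v_j\beta'(v_j-y)\big)=yG'(y)=my^2\le\frac{my^2}2+\frac{E^2}{8m}.$$
It also follows from (15) that, for large $n$, the support of $\nabla^2\phi_y$ at time $t=\tau_n$ is contained in
$$\Omega(t)=\{x:\operatorname{dist}(x,Z(\lfloor t\rfloor))\ge(\tfrac12-2\eta)\lambda\log\lfloor t\rfloor\}.$$
Since the $\tau_n$ were arbitrary, both conclusions hold uniformly over $t\in[n,t_n]$ and all maximizers.

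The function $\Psi$ is Lipschitz on $[n,t_n]$. For almost every $t$, its derivative equals $\partial_t\Psi_y$ at a maximizer. Since $\phi_y\ge0$ and $|\nabla^2\phi_y|\le C$, identity (13) gives
$$\Psi'(t)\le o(1)\,s'(t)+C\int_{\Omega(t)}|\Theta|\,dx\qquad(n\to\infty).$$
The last term is integrable in time at infinity, by Lemma 8, (11) and $\sigma(1-4\eta)\lambda>1$. Hence
$$\Psi(t_n)\le\Psi(n)+o(s(t_n)).$$

**Conclusion.** For $\tau_n=n$, all $v_j$ vanish. Since $E\beta(y)\le my^2/2+E^2/(8m)$ for all $y$, we get $\Psi(n)\le o(s(n))$. So the limit configuration for $\tau_n=t_n$ satisfies
$$\frac12\sum m_j|v_j-y|\le\frac{my^2}2+\frac{E^2}{8m}\qquad(|y|\le E/m).\tag{16}$$
Taking $y=\pm E/(2m)$ gives $\sum m_jv_j=0$.

By the choice of $t_n$ and $\omega_n$, one of the $v_j$, say $v_1$, is at least $\ell+\delta$. The left side of (16) is at least
$$\frac12\Big(m_1(v_1-y)-\sum_{j\ne1}m_j(v_j-y)\Big)=m_1v_1+\frac{E-2m_1}2\,y .$$
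Taking $y=(E-2m_1)/(2m)$ yields $v_1\le(E-m_1)/(2m)\le\ell$. This contradiction proves Theorem 2(b). ∎

## References

[AMPW] W. Ao, M. Musso, F. Pacard, J. Wei, *Solutions without any symmetry for semilinear elliptic problems*, arXiv:1401.0271.

[BRS] N. Burq, G. Raugel, W. Schlag, *Long time dynamics for damped Klein–Gordon equations*, Ann. Sci. Éc. Norm. Supér. 50 (2017); arXiv:1505.05981.

[CD] R. Côte, H. Du, *Construction of multi solitary waves with symmetry for the nonlinear damped Klein–Gordon equation*, arXiv:2411.11703.

[CMY] R. Côte, Y. Martel, X. Yuan, *Long-time asymptotics of the one-dimensional damped nonlinear Klein–Gordon equation*, Arch. Ration. Mech. Anal. 239 (2021); arXiv:2002.01826.

[CMYZ] R. Côte, Y. Martel, X. Yuan, L. Zhao, *Description and classification of 2-solitary waves for nonlinear damped Klein–Gordon equations*, Comm. Math. Phys. 388 (2021).

[CY] R. Côte, X. Yuan, *Asymptotics of solutions with a compactness property for the nonlinear damped Klein–Gordon equation*, arXiv:2102.11178.

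[F] E. Feireisl, *Finite energy travelling waves for nonlinear damped wave equations*, Quart. Appl. Math. 56 (1998).

[HP] M. Hairer, N. Pillai, *Regularity of laws and ergodicity of hypoelliptic SDEs driven by rough paths*, Ann. Probab. 41 (2013).

[I] K. Ishizuka, papers on $(1,3)$-, $(2,2)$- and $(1,6)$-sign solitons for the damped nonlinear Klein–Gordon equation, arXiv:2602.01205, 2609.13207, 2611.26635, and the references there.

[JT] L. Jeanjean, K. Tanaka, *A positive solution for a nonlinear Schrödinger equation on $\mathbb R^N$*, Indiana Univ. Math. J. 54 (2005).

[L] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The locally compact case*, I and II, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984).

[LZ] Z. Li, L. Zhao, *Asymptotic decomposition for nonlinear damped Klein–Gordon equations*, arXiv:1511.00437.

[N] N. Nadirashvili, *On stationary solutions of two-dimensional Euler equation*, arXiv:1206.5312.
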